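\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Pol}{\operatorname{Pol}}
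\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\reg}{{\rm reg}}

\begin{document}

\title{Deformation spaces of terminal and log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper shows that, in every dimension, the deformation spaces of terminal and klt singularities are severely restricted. We prove a criterion for quotient singularities and then verify it for three classes of deformation problems. Everything is over $\C$.

A {\it branch} of an analytic germ $D$ is the normalization $S$ of an irreducible component of $D_{\rm red}$. We call the branch {\it ordinary} if $D$ is generically reduced along that component and $S\to D$ is an immersion outside a subset of codimension $\geq 2$ in $S$. A generically reduced component that is regular in codimension 1 gives an ordinary branch. If $D$ is normal, or only seminormal, then all its branches are ordinary.

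\begin{thm}\label{local.thm}
Let $(0\in X)$ be an isolated klt singularity of dimension $\geq 3$ and $\Def(X)$ the base of its miniversal deformation. Then every ordinary branch of $\Def(X)$ is isomorphic to $(\C^m,0)/G$ for some finite group $G$. In particular, if $\Def(X)$ is normal then it is smooth or a quotient singularity.
\end{thm}

\begin{thm}\label{global.thm}
Let $X$ be a projective klt variety such that either
\begin{enumerate}
\item $-K_X$ is ample, or
\item $K_X\sim_{\QQ}0$ and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$.
\end{enumerate}
Let $\Def(X)$ be the base of its miniversal $\QQ$-Gorenstein deformation. Then every ordinary branch of $\Def(X)$ is isomorphic to $(\C^m,0)/G$ for some finite group $G$.
\end{thm}

Here a deformation is {\it $\QQ$-Gorenstein} if all reflexive powers of the relative dualizing sheaf are flat and commute with base change.

\begin{cor}\label{murphy.cor}
Let $X$ be as in (\ref{local.thm}) or (\ref{global.thm}).
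\begin{enumerate}
\item If $W$ is a normal singular germ that is not a quotient singularity, for instance $(x_1x_2=x_3x_4)$, then no generically reduced component of $\Def(X)$ is isomorphic to $W$ up to smooth factors. Thus Murphy's law \cite{vakil} fails for these three classes, and for the K-moduli stacks of Fano varieties.
\item If $\Def(X)$ is a complete intersection that is regular in codimension 2, then $X$ is unobstructed.
\end{enumerate}
\end{cor}

The first part is immediate. The second holds since the smooth locus of such a complete intersection has no nontrivial connected finite \'etale cover \cite[X.3.4]{sga2}.

\begin{say}[Previous results]
Terminal 3-fold singularities are cyclic quotients of hypersurface singularities \cite{reid}, so their deformation spaces are smooth. Koll\'ar \cite{k-new} raised the question of the sense, if any, in which terminal singularities stay essentially bounded in higher dimensions. He showed that already in dimension 4 there is no bound on the embedding dimension, even if the link is simply connected and the class group is trivial. It was then conceivable that terminal singularities are wild in the strongest sense, with every singularity type occurring on their deformation spaces. Theorem \ref{local.thm} rules this out.

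The branches are known to be smooth for quotient surface singularities \cite{ksb} and for isolated toric Gorenstein 3-fold singularities \cite{altmann}. In the latter case $\Def(X)$ can be reducible or nonreduced, so one cannot expect unobstructedness in general. The same happens for Calabi--Yau 3-folds \cite{gross} and for Fano varieties \cite{kp, petracci, pv}. Petracci \cite{petracci} left open whether Murphy's law holds for K-moduli. Unobstructedness theorems for singular Calabi--Yau varieties, such as \cite{namikawa, fl}, assume complete intersection singularities. We make no assumption on the equations of $X$.

The analogous statement for log canonical singularities fails already for surfaces. The deformation space of a simple elliptic singularity of degree 6 is, up to a smooth factor, the cone over $\PP^1\times\PP^2$ \cite{merindol}.
\end{say}

\begin{say}[The method]
For Calabi--Yau manifolds, the curvature of the Weil--Petersson metric is bounded from below; see \cite{wang}. We prove an algebraic counterpart of this for the tangent sheaf of an ordinary branch. Then we adapt the idea of Mori's characterization of projective space \cite{mori}, with small analytic discs in place of rational curves. Our space of discs is a variant of Drinfeld's finite dimensional model of the arc space \cite{drinfeld}.

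To get the first family of discs we use the following recent theorem of Z.~Xu \cite[Thm.~1.1]{xu-free}.
\begin{equation}\label{free.eq}
\mbox{\it Every klt Fano variety has a free rational curve in its smooth locus.}
\end{equation}
That free curves can be used to detect quotient singularities is also mentioned in \cite{xu-quot}, for bases of Lagrangian fibrations.
\end{say}

\subsection*{A criterion for quotient singularities}{\ }

From now on smooth germs are counted among the quotient singularities.

\begin{thm}\label{crit.thm}
Let $(0\in S)$ be a normal affine variety of dimension $m\geq 2$. Let $\pi:S'\to S$ be a projective, generically finite Galois morphism such that $S'$ is smooth and $\pi^{-1}(0)_{\rm red}$ is an snc divisor. Assume that there is a Galois invariant, locally free subsheaf $\cC\subset\Omega^1_{S'}$ of rank $m$ such that
\begin{enumerate}
\item $\pi^*\Omega^1_S$ maps into $\cC$ at the generic point of every divisor that is not contracted by $\pi$,
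\item $\cC^{\vee}$ is nef on every fiber of $\pi$, and
\item local sections of $\cC$ restrict to the zero form on every irreducible component of $\pi^{-1}(0)_{\rm red}$.
\end{enumerate}
Then $(0\in S)$ is a quotient singularity.
\end{thm}

The proof occupies (\ref{klt.lem}--\ref{end.say}). Fix a dense open set $S^\circ\subset S_\reg$ over which $\pi$ is \'etale and $\cC=\Omega^1_{S'}$. Note that $0\notin S^\circ$.

\begin{lem}\label{klt.lem}
There is an effective $\QQ$-divisor $\Theta$ such that $(S,\Theta)$ is klt.
\end{lem}

Proof. Write $\det\cC=\omega_{S'}(-J)$ with $J\geq 0$. Let $r:S'\to W$ be the quotient by the Galois group and $R$ its ramification divisor. Define $B_W$ by $r^*B_W=R-J$. Then $r^*(K_W+B_W)=K_{S'}-J$. Hence $(W,B_W)$ is sub-klt \cite[5.20]{km}, and $-(K_W+B_W)$ is nef over $S$ by (\ref{crit.thm}.2). By (\ref{crit.thm}.1), the push-forward of $B_W$ to $S$ is effective.

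Since $W\to S$ is birational, we can write $-(K_W+B_W)\sim_{\QQ}H_\epsilon+\epsilon F$, where $F\geq 0$ is fixed, $0<\epsilon\ll1$, and $H_\epsilon$ is a general ample $\QQ$-divisor. Let $\Theta$ be the push-forward of $B_W+H_\epsilon+\epsilon F$. \qed

\begin{lem}\label{surface.lem}
Let $(0\in S,\Theta)$ be an affine klt pair of dimension $\geq 2$ and $0\neq\Delta\in\cO(S)$. Then there is a holomorphic map $\Gamma:(\C^2,0)\to(S,0)$ such that $\Gamma^{-1}(\Sing S)\subset\{0\}$ and $\Delta\circ\Gamma\neq 0$.
\end{lem}

Proof. First note that (\ref{free.eq}) also holds for a variety $V$ of Fano type. Indeed, the anticanonical model $V'$ of a small $\QQ$-factorialization of $V$ is a klt Fano variety, and $V'\dashrightarrow V$ is an open embedding outside a subset of codimension $\geq 2$. A general free curve avoids any given subset of codimension $\geq 2$ \cite[II.3.7]{k-rc}.

Let $\nu$ be the valuation of a Koll\'ar component over $0$ \cite[Lem.~1]{cxu} and set ${\mathfrak a}_i=\{g\in \cO(S):\nu(g)\geq i\}$. The spectrum of the Rees algebra $\bigoplus_{i\in{\mathbb Z}}{\mathfrak a}_iw^{-i}$ is of finite type and flat over $\A^1_w$. Its central fiber $S_0=\Spec\bigoplus{\mathfrak a}_i/{\mathfrak a}_{i+1}$ is a normal cone with a faithful $\Gm$-action, and it is klt with a suitable invariant boundary \cite[Sec.~2.4]{lx}. Therefore the projective cone
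$$
V:=\bigl((S_0\times\A^1)\setminus\{0\}\bigr)/\Gm,
$$
where $\A^1$ has weight 1, is of Fano type.

Let $B_0\subset S_0$ be the union of the vertex, of $\Sing S_0$ and of the zero set of the initial ideal of $\Sing S$. Both $B_0\times\A^1$ and the set of points with nontrivial stabilizer have codimension $\geq 2$ in $S_0\times\A^1$. Take a free curve $\PP^1\to V_\reg$ that avoids their images and on which the initial form of $\Delta$ is not identically zero. Lifting it to the cones and projecting to $S_0$ gives
$$
\Gamma_0:\C^2\setminus\{0\}\to S_0\setminus B_0\quad\mbox{with}\quad \Gamma_0(\lambda v)=\lambda^c\cdot\Gamma_0(v)
$$
for some $c>0$. The pull-back of $T_{S_0\times\A^1}$ descends to a bundle on $\PP^1$ that is an extension of the pull-back of $T_V$ by $\cO_{\PP^1}$, hence nef. So $\Gamma_0^*T_{S_0}$ descends to a nef bundle $N$.

We lift $\Gamma_0$ equivariantly to the spectrum of the Rees algebra, modulo increasing powers of $w$. The $j$th obstruction lies in $H^1(\PP^1,N(jc))=0$. Setting $w=1$, we get a local homomorphism $\cO_{S,0}\to\C[[y,t]]$. It maps $g\in{\mathfrak a}_i$ to a series of order $\geq ic$ whose term of degree $ic$ is the pull-back by $\Gamma_0$ of the class of $g$ in ${\mathfrak a}_i/{\mathfrak a}_{i+1}$. Thus $\Delta$ has nonzero image, and the ideal of $\Sing S$ generates an ideal containing a power of $(y,t)$. Both properties survive a sufficiently close convergent approximation \cite{artin-an}. \qed

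\begin{say}[A norm on differentials]\label{norm.say}
Choose a Galois invariant Hermitian metric on $\cC$. It gives a norm $\|\ \|$ on $\Omega^1_{S^\circ}$ and a dual norm on $T_{S^\circ}$.

\medskip
{\it Claim \ref{norm.say}.1. Let $T$ be a complex manifold and $\Gamma:T\to S$ a holomorphic map such that $\Gamma^{-1}(S^\circ)$ is dense. Let $\eta$ be a meromorphic section of $\Gamma^*\Omega^1_S$. If $\|\eta\|$ is bounded near every point outside an analytic subset of codimension $\geq2$, then it is bounded near every point.}
\medskip

Indeed, let $T'$ be a resolution of the closure of $\Gamma^{-1}(S^\circ)\times_SS'$ in $T\times S'$. Then $T'\to T$ is projective and generically finite, and $\eta$ is a meromorphic section of the pull-back of $\cC$. After further blow-ups it spans a line subbundle $\cO_{T'}(M)$, where $M$ is the divisor of $\eta$. By assumption the negative part of $M$ is contracted in $T$, and $-M$ is nef over $T$ by (\ref{crit.thm}.2). The negativity lemma \cite[3.39]{km}, applied over the Stein factorization, gives $M\geq 0$. This proves the claim.

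Let $S_q\subset S$ be the open set of quotient singularities. Its complement has codimension $\geq 3$ by (\ref{klt.lem}) and \cite[Sec.~9]{gkkp}. By a {\it chart} we mean a local uniformization $V\to S_q$ that is \'etale in codimension 1, with $V$ smooth. Combining (\ref{crit.thm}.1) with the claim gives the following.

\medskip
{\it Claim \ref{norm.say}.2. Holomorphic 1-forms on a chart have locally bounded norm.}
\end{say}

\begin{say}[A space of discs]\label{discs.say}
Choose a finite morphism $x:S\to\A^m$ with $x(0)=0$ and a primitive element $u\in\cO(S)$, with minimal polynomial $F(x,u)$. Let $\Delta\in\C[x]$ be a nonzero multiple of the discriminant of $F$ that vanishes on $S\setminus S^\circ$ and is divisible on $S_\reg$ by the Jacobian determinant of $x$. Then $F_u$ divides $\Delta$, and $\Delta\cdot\cO(S)\subset\C[x,u]$.

Consider all holomorphic germs $\Gamma:(\C^2_{y,t},0)\to(S,0)$ such that
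$$
\Gamma^{-1}(\Sing S)\subset\{0\}\quad\mbox{and}\quad d:=\ord_t\Delta\bigl(\Gamma(0,t)\bigr)<\infty.
$$
These exist by (\ref{surface.lem}). Choose one with $d$ minimal and set $k:=3d+1$.

We may assume that the $x_i\circ\Gamma$ are polynomials in $t$ of degree $<k$. To see this, view $x,u,\Delta$ as functions of $(y,t)$, and let $\tilde x$ be the remainder of the Weierstrass division of $x$ by $t\Delta^3$. By Hensel's lemma, $F(\tilde x,\tilde u)=0$ has a solution $\tilde u\equiv u \bmod t\Delta^2$. Write any $z\in\cO(S)$ as $R(x,u)/\Delta(x)$ with $R$ a polynomial. Then $R(\tilde x,\tilde u)/\Delta(\tilde x)$ is holomorphic and congruent to $z$ modulo $t\Delta$. This defines a new map to $S$. It agrees with $\Gamma$ along $(\Delta=0)$ and changes $\Delta$ only by a unit.

Fix a small disc $0\in \DD\subset\C_t$ such that $\Delta(\Gamma(0,t))$ vanishes on $\bar\DD$ only at $t=0$. Let $\Pol$ be the vector space of $m$-tuples of polynomials of degree $<k$. If $x(t)\in\Pol$ is close to $x(\Gamma(0,t))$, then $\Delta(x(t))$ has $d$ zeros in $\DD$, all far from $\partial\DD$. So, near $\partial\DD$, the map $x(t)$ has a unique lift to $S$ close to $\Gamma(0,t)$. This lift extends to a {\it disc} $\gamma:\DD\to S$ iff its negative Laurent coefficients vanish. These conditions define an analytic set $\cA^+$ in an open subset of $\Pol$.

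Let $\cA\subset\cA^+$ be an irreducible component containing the discs $\Gamma(y,\cdot)$. The discs that meet $\Sing S$ form a proper analytic subset of $\cA$. Hence every $\gamma\in\cA$ lies on a curve germ whose other points are discs in $S_\reg$. By the minimality of $d$,
$$
\mbox{if $\gamma\in\cA$ and $\gamma(0)=0$, then $\Delta\circ\gamma$ vanishes only at $t=0$.}
\eqno{(\ref{discs.say}.1)}
$$

Let $\tilde\cA$ be the normalization of $\cA$, with evaluation map $\ev:\tilde\cA\times\DD\to S$. Let $\cA^q\subset\tilde\cA$ be the set of smooth points whose discs lie in $S_q$. The preimage of $\Sing S$ has codimension $\geq 2$ in the manifold $\cA^q\times\DD$. Thus $\ev$ lifts locally to the charts, and on $\cA^q\times\DD$ the reflexive sheaf
$$
{\mathcal T}:=(\ev^*\Omega^1_S)^\vee
$$
is the pull-back of their tangent bundles.

For $\gamma\in\cA^q$, the map $dx$ identifies the sections of ${\mathcal T}|_{\gamma\times\DD}$ with a submodule $E_\gamma\subset\cO(\DD)^m$. Its colength $e$ is at most $d$, since $\det dx$ divides $\Delta$. So $E_\gamma$ contains $g\cdot\cO(\DD)^m$ for a monic polynomial $g$ of degree $e$. Since $k\geq e+1$,
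$$
\Pol\to\cO(\DD)^m/(t-t_0)E_\gamma\quad\mbox{is surjective for every $t_0\in\DD$.}
\eqno{(\ref{discs.say}.2)}
$$
We claim that
$$
\cA^q\to\Pol\ \mbox{ is an immersion and }\ T_\gamma\cA^q=E_\gamma\cap\Pol.
\eqno{(\ref{discs.say}.3)}
$$
Glue the charts along the graph of $\gamma$. This gives a manifold that is submersive over a neighborhood of $\bar\DD$, with $\gamma$ as a section. By the tubular neighborhood theorem for Stein submanifolds, the nearby sections form an open subset of ${\mathfrak B}^m$, where ${\mathfrak B}$ is the disc algebra. Composition with $x$ maps this open set holomorphically to ${\mathfrak B}^m$. The differential at $\gamma$ is injective and, by (\ref{discs.say}.2), transversal to $\Pol$.

So the preimage of $\Pol$ is a smooth germ that embeds into $\cA^+$, with tangent space $E_\gamma\cap\Pol$. It contains the image of the germ $(\cA^q,\gamma)$, which is a local irreducible component of $\cA^+$. The two are therefore equal, which proves (\ref{discs.say}.3).
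\end{say}

\begin{say}[Discs through the origin]\label{origin.say}
The condition $\gamma(0)=0$ is given on $\cA$ by the $m$ equations $x(0)=0$. Let $\cA_0$ be an irreducible component of this locus. Then
$$
\dim\cA_0\geq\dim\cA-m.
\eqno{(\ref{origin.say}.1)}
$$
Fix a general point $\gamma\in\cA_0$. We may assume that the locus is smooth at $\gamma$ and that Whitney's condition (a) holds there \cite{whitney}: every limit at $\gamma$ of tangent spaces of $\cA_\reg$ contains $T_\gamma\cA_0$. The same then holds for limits of tangent spaces of $\cA^q$.

By (\ref{discs.say}.1), the map $\cA_0\times(\DD\setminus\{0\})\to S$ has image in $S^\circ$. After a substitution $t=s^N$ it lifts, locally on $\cA_0$, to $S'$. The lift is meromorphic along $(s=0)$, hence holomorphic at $(\gamma,0)$ since $\gamma$ is general. It maps $(s=0)$ into a component of $\pi^{-1}(0)$. View $\xi\in T_\gamma\cA_0$ as a vector field along $\gamma$. Then (\ref{crit.thm}.3) gives
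$$
\lim_{t\to0}\|\xi(t)\|=0.
\eqno{(\ref{origin.say}.2)}
$$
We choose a preimage of $\gamma$ in $\tilde\cA$ and denote it by $\gamma$ as well.
\end{say}

\begin{lem}\label{limit.lem}
Let $y\mapsto(\gamma_y,t_y)$ be a holomorphic curve in $\tilde\cA\times\DD$ such that $(\gamma_0,t_0)=(\gamma,0)$ and $\gamma_y\in\cA^q$ for $y\neq0$. For $y\neq 0$ set
$$
K_y:=(t-t_y)E_{\gamma_y}\cap\Pol.
$$
Then $\lim_{y\to0}K_y=T_\gamma\cA_0$. In particular, $\dim\cA_0=\dim\cA-m$.
\end{lem}

Proof. Let $\cE$ be the double dual of the pull-back of ${\mathcal T}$ by $(y,t)\mapsto(\gamma_y,t)$. It is a reflexive sheaf on a smooth surface, hence locally free. By (\ref{discs.say}.1), it is the pull-back of the tangent bundles of the charts away from $(0,0)$.

The determinant of $dx:\cE\to\cO^m$ divides $\Delta$. Thus $\cO^m/\cE$ and $\cO^m/(t-t_y)\cE$ are finite and flat over the $y$-disc, of degrees $e$ and $e+m$. As in (\ref{discs.say}.2), $\Pol$ surjects onto all their fibers, including those over $y=0$. Set $E_0:=H^0(\DD,\cE|_{y=0})$. We obtain
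$$
\lim T_{\gamma_y}\cA^q=E_0\cap\Pol\quad\mbox{and}\quad\lim K_y=tE_0\cap\Pol.
$$
The second space has dimension $\dim\cA-m$.

Let $\xi\in T_\gamma\cA_0$. By Whitney's condition, $\xi\in E_0$. Let $\eta$ be any section of $\cE^\vee$ near $(0,0)$. Its norm is locally bounded away from $(0,0)$ by (\ref{norm.say}.2), hence also at $(0,0)$ by (\ref{norm.say}.1). By (\ref{origin.say}.2), $\eta(\xi)$ vanishes at $t=0$. Since $\eta$ is arbitrary, $\xi\in tE_0$. Thus $T_\gamma\cA_0\subset\lim K_y$, and equality follows from (\ref{origin.say}.1). \qed

\begin{say}[End of the proof of (\ref{crit.thm})]\label{end.say}
Choose a linear map $\lambda:\Pol\to\C^a$ that is an isomorphism on $T_\gamma\cA_0$, and consider
$$
\Psi:\tilde\cA\times\DD\to S\times\C^a\times\DD,\qquad(\gamma',t)\mapsto\bigl(\gamma'(t),\lambda(\gamma'),t\bigr).
$$
The point $(\gamma,0)$ is isolated in its fiber, and the two sides have the same dimension by (\ref{limit.lem}). So $\Psi$ is a finite surjection of germs at $(\gamma,0)$.

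By (\ref{discs.say}.1), a disc near $\gamma$ can meet $S\setminus S_q$ only for $t$ near $0$. Since $\Psi$ is finite, such pairs $(\gamma',t)$ form a set of codimension $\geq 3$. Thus $\tilde\cA\setminus\cA^q$ has codimension $\geq2$ near $\gamma$.

Assume that $\Psi$ ramifies along a divisor through $(\gamma,0)$. Take a curve $(\gamma_y,t_y)$ in this divisor as in (\ref{limit.lem}), with $\gamma_y(t_y)\in S_\reg$ for $y\neq0$. The kernel of $d\Psi$ at $(\gamma_y,t_y)$ is $K_y\cap\ker\lambda$. In the limit we get $T_\gamma\cA_0\cap\ker\lambda\neq0$, a contradiction.

So $\Psi$ is \'etale in codimension 1. For small $t\neq0$ the target is smooth at $\Psi(\gamma,t)$, so $\Psi$ is \'etale at $(\gamma,t)$ by purity of the branch locus. Therefore $\tilde\cA$ is smooth at $\gamma$.

Now $\Psi$ is a finite cover of $(S\times\C^{a+1},0)$ by a smooth germ, and it is \'etale in codimension 1. Hence it restricts to the universal cover of the smooth locus. Thus the local fundamental group of $S_\reg$ is finite. If $\tilde S\to S$ is the corresponding Galois cover, then $\tilde S\times\C^{a+1}$ is smooth, and so is $\tilde S$. \qed
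\end{say}

\subsection*{Families with a volume form}{\ }

The bundle $\cC$ will come from Hodge theory. To handle isolated singularities, we have to allow compactifications whose fibers are arbitrarily bad at infinity. The next definition lists what is needed. Throughout, $(0\in D)$ is an affine scheme of finite type, which we shrink freely. Eigenspaces are indicated by superscripts.

\begin{defn}\label{adm.defn}
Let $f:Z\to D$ be flat and projective, with CM fibers of pure dimension $n$. Let a finite cyclic group act on $Z$ over $D$, let $\chi$ be a character and $\phi\in H^0(Z,\omega_{Z/D})^\chi$. Let $U\subset Z$ be an open set that is smooth over $D$.

Let $T$ be a smooth variety with a morphism to $D$, and $E\subset T$ a smooth divisor, possibly empty. A {\it model} over $(T,E)$ is a projective morphism $Y\to Z_T$ that is an isomorphism over $U_T$, such that $Y$ is smooth, $U_T$ is dense in $Y$, and $Y_E$ is a reduced snc divisor.

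We call these data {\it admissible} if the following hold.
\begin{enumerate}
\item $P:=H^n(Z,\cO_Z)^{\chi^{-1}}$ is a free $\cO_D$-module and $\Hom(\Omega^1_{Z_0},\omega_{Z_0})^\chi=0$.
\item For every $s\in D$, the germ of $\phi_s$ is zero at each generic point of $Z_s$ that is not in $U$.
\item For every model, $\phi|_{U_T}$ extends to a section of $\omega_{Y/T}$, and this section vanishes along every component of $Y_E$ that is disjoint from $U_T$.
\end{enumerate}
\end{defn}

\begin{say}[The Kodaira--Spencer map]\label{ks.say}
Given admissible data, let $L$ be the cotangent complex of $Z/D$ and set $Q:=H^{n-1}(Z,L)^{\chi^{-1}}$. This is a finite $\cO_D$-module. By (\ref{adm.defn}.1), Serre duality and Nakayama's lemma, $H^i(Z,L)^{\chi^{-1}}=0$ for $i\geq n$. So Grothendieck duality gives, for every finite $\cO_D$-module $M$,
$$
\Hom(Q,M)=\Ext^1_Z(L,\omega_{Z/D}\otimes M)^\chi.
\eqno{(\ref{ks.say}.1)}
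$$
The Kodaira--Spencer class $L\to f^*\Omega^1_D[1]$ induces a map
$$
\delta:Q\to P\otimes\Omega^1_D.
$$
We view $\phi$ as a linear form on $P$ and set
$$
\kappa:=(\phi\otimes1)\circ\delta:Q\to\Omega^1_D.
$$
For $v\in\Hom(\Omega^1_D,M)$, the element $v\kappa$ corresponds under (\ref{ks.say}.1) to $\phi$ times the Kodaira--Spencer class of $v$.
\end{say}

\begin{prop}\label{hodge.prop}
Assume that $D$ carries admissible data for which $\kappa$ is a split surjection. Then every ordinary branch of $(0\in D)$ is a quotient singularity.
\end{prop}

Proof. Represent the branch by a normal affine variety $(0\in S)$ of dimension $m$, mapping to $D$. We may assume that $m\geq2$. We construct a bundle as in (\ref{crit.thm}) in three steps.

\begin{say}[Hodge bundles]\label{hodge.say}
Since $D$ is generically reduced along the branch, there is a smooth dense open set $S^\circ\subset S\setminus\{0\}$ that is also open in $D$. After shrinking it, there is a model $g:Y\to S^\circ$ that is smooth over $S^\circ$, with $U$ dense in every fiber.

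Take a finite \'etale Galois cover of $S^\circ$ that trivializes the monodromy of $R^ng_*{\mathbb Z}/({\rm torsion})$ modulo 3. Extend it to a projective Galois morphism $\pi:S'\to S$ such that $S'$ is smooth, and $B:=S'\setminus\pi^{-1}(S^\circ)$ and $\pi^{-1}(0)_{\rm red}$ are snc divisors. All local monodromies are now unipotent. Let $(\bigoplus\cH^i,\theta)$ be the Higgs bundle obtained by grading the canonical extension with the Hodge filtration \cite{schmid}. Its formation commutes with pull-backs. We use the piece
$$
\theta:\cH^1\to\cH^0\otimes\Omega^1_{S'}(\log B),
$$
where $\cH^0$ and $\cH^1$ extend $R^ng_*\cO_Y$ and $R^{n-1}g_*\Omega^1_{Y/S^\circ}$.

Let $(T,E)\to S'$ be a morphism such that $T\setminus E$ maps to $S'\setminus B$. Shrink $T$ around a generic point of $E$ and take a ramified cover. By semistable reduction \cite{kkms}, which does not change the locus where the morphism is smooth, the pull-back of $Y$ then extends to a model over $(T,E)$. We again denote it by $g:Y\to T$. By \cite{steenbrink}, the sheaves $R^{j}g_*\Omega^i_{Y/T}(\log Y_E)$ are locally free and commute with base change, and for $j=n-i$ they are the pull-backs of the $\cH^i$.

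Apply this along the components of $B$. Pull-back from $Z$ to $Y$ and, by (\ref{adm.defn}.3), pairing with $\phi$ define maps
$$
p:P\otimes\cO_{S'}\to\cH^0,\qquad q:Q\otimes\cO_{S'}\to\cH^1,\qquad\phi_Y:\cH^0\to\cO_{S'}.
$$
They are regular in codimension 1, hence everywhere.

Let $\iota:\Omega^1_D\otimes\cO_{S'}\to\Omega^1_{S'}$ be the natural map. With a suitable sign, $\theta$ is cup product with the Kodaira--Spencer class. This class is functorial, so
$$
\theta\circ q=(p\otimes\iota)\circ\delta.
\eqno{(\ref{hodge.say}.1)}
$$
For $s\in S^\circ$, the trace from $Y_s$ to $Z_s$ of the extension of $\phi|_{U_s}$ agrees with $\phi_s$ at all generic points, by (\ref{adm.defn}.2). Since $\omega_{Z_s}$ has no embedded points, they are equal. Thus $\phi_Y\circ p=\phi$. Setting
$$
\tau:=(\phi_Y\otimes1)\circ\theta:\cH^1\to\Omega^1_{S'}(\log B),\quad\mbox{we get}\quad\tau\circ q=\iota\circ\kappa.
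\eqno{(\ref{hodge.say}.2)}
$$
\end{say}

\begin{lem}\label{vanish.lem}
Let $(T,E)\to S'$ be as in (\ref{hodge.say}) and assume that $E$ maps to a point $s\in S$. Then the induced map $\tau_T:\cH^1_T\to\Omega^1_T(\log E)$ vanishes along $E$.
\end{lem}

Proof. We may shrink $T$ and pass to a ramified cover, so that there is a semistable model $g:Y\to T$. Let ${\mathcal G}$ be the quotient of $\Omega^n_Y(\log Y_E)$ by the forms that have two factors from $\Omega^1_T(\log E)$. There is an exact sequence of vector bundles
$$
0\to g^*\Omega^1_T(\log E)\otimes\Omega^{n-1}_{Y/T}(\log Y_E)\to{\mathcal G}\to\omega_{Y/T}\to0.
$$
Under Serre duality, $\pm\tau_T$ is the image of $\phi$ by the connecting map. By base change, it is enough to lift $\phi|_{Y_E}$ to a section of $\Omega^n_Y(\log Y_E)|_{Y_E}$.

Let $Y_i$ be a component of $Y_E$ that meets $U_T$, and $\partial_i\subset Y_i$ its intersection with the other components. Then $Y_i\cap U_T$ is a component of $U_s\times E$. By (\ref{adm.defn}.3) applied over a point, $\phi|_{U_s}$ is holomorphic on a smooth compactification of $U_s$. So its pull-back extends to a holomorphic $n$-form $\phi_i$ on $Y_i$.

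The divisor $\partial_i$ is disjoint from $U_T$, so its image in $Z_s$ has dimension $<n$. Hence $\phi_i$ restricts to zero on every component of $\partial_i$. That is,
$$
\phi_i\in H^0\bigl(Y_i,\Omega^n_{Y_i}(\log\partial_i)(-\partial_i)\bigr)\subset H^0\bigl(Y_i,\Omega^n_Y(\log Y_E)|_{Y_i}(-\partial_i)\bigr).
$$
Thus $\phi_i$ extends by zero to $Y_E$. By (\ref{adm.defn}.3), $\sum\phi_i$ is the required lift. \qed

\begin{say}[End of the proof of (\ref{hodge.prop})]
Choose generators $\sigma_1,\dots,\sigma_l$ of the module $\Hom(\Omega^1_D,Q)$, with $\kappa\sigma_1={\rm id}$. Let $\cC\subset(\cH^1)^{\oplus l}$ be the saturation of the image of
$$
(q\sigma_1,\dots,q\sigma_l):\Omega^1_D\otimes\cO_{S'}\to(\cH^1)^{\oplus l}.
$$
By (\ref{hodge.say}.2), $\tau q\sigma_1=\iota$, which is an isomorphism outside $B$. So $\cC$ has rank $m$. After equivariant blow-ups inside $B$, we may assume that it is a subbundle.

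Applying $\tau$ to the first coordinate embeds $\cC$ into $\Omega^1_{S'}(\log B)$ as a Galois invariant subsheaf that contains the image of $\iota$. Since $S\to D$ is an immersion in codimension 1, (\ref{crit.thm}.1) holds. By (\ref{vanish.lem}) applied to curves transversal to $B$, the residues of $\tau$ vanish, so $\cC\subset\Omega^1_{S'}$. By (\ref{vanish.lem}) applied to the components of $\pi^{-1}(0)$, we get (\ref{crit.thm}.3).

It remains to prove (\ref{crit.thm}.2); this is where all the $\sigma_a$ are needed. Every $\epsilon\in\End(\Omega^1_D)$ equals $\kappa(\sigma_1\epsilon)$, so the $\kappa\sigma_b$ generate $\End(\Omega^1_D)$. Since $P$ is free, there are $w_{ab}\in P$ such that $\delta\sigma_a=\sum_bw_{ab}\otimes\kappa\sigma_b$. By (\ref{hodge.say}.1--2), every local section $(c_1,\dots,c_l)$ of $\cC$ satisfies
$$
\theta(c_a)=\textstyle\sum_bp(w_{ab})\otimes\tau(c_b).
$$
Thus $\theta$ kills $\cC$ wherever $\tau$ vanishes.

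Now let $C$ be a smooth projective curve and $\nu:C\to\pi^{-1}(s)$ a nonconstant morphism. After blowing up $S'$ inside $B$ and replacing $C$ by a finite cover, we may assume that $\pi^{-1}(s)$ is a union of components of $B$. By (\ref{vanish.lem}), $\tau$ vanishes along it. So $\nu^*\cC$ is a subbundle of $\nu^*(\cH^1)^{\oplus l}$ that is killed by $\nu^*\theta$, where $\nu^*\theta$ has coefficients in $\nu^*\Omega^1_{S'}(\log B)$.

We use the following form of the semipositivity theorem. Let $(\cH,\theta)$ be the logarithmic Higgs bundle of a polarized variation of Hodge structure with unipotent local monodromies on a projective snc pair. Let $\nu$ be any morphism from a smooth projective curve, possibly with image in the boundary. Then every subsheaf of $\ker(\nu^*\theta)$ has degree $\leq0$. This is a special case of the characteristic 0 version of \cite[Thm.~0.2]{langer}.

Applied on a compactification of $S'$, it shows that all line subbundles of $\nu^*\cC$ have degree $\leq 0$. So $\cC^\vee$ is nef on the fibers of $\pi$, and (\ref{crit.thm}) applies. \qed
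\end{say}

\subsection*{Splitting the Kodaira--Spencer map}{\ }

Let $X$ be as in (\ref{local.thm}) or (\ref{global.thm}). Its miniversal deformation is represented by a flat morphism $\cX\to(0\in D)$ of schemes of finite type. In the first case we can take $\cX$ affine \cite{elkik-alg}. In the second case we can take it projective over $D$, since $H^2(X,\cO_X)=0$ \cite{artin-alg, ah}.

Let $A=\cO_{D,0}/{\mathfrak m}^j$. For a finite $A$-module $M$, let $T^1(M)$ be the set of isomorphism classes of extensions of $\cX_A$ over the trivial square zero extension $A\oplus M$. In the projective case these are required to be $\QQ$-Gorenstein. Pulling back $\cX$ gives a map
$$
\ks:\Hom(\Omega^1_D,M)\to T^1(M).
$$
It is surjective by versality, and injective for $M=\C$ by minimality.

\begin{lem}\label{split.lem}
Assume that $D$ carries admissible data and that, for every $j$, there are maps $\rho:\Hom(Q,M)\to T^1(M)$, functorial in $M$, such that $\rho(v\kappa)=\ks(v)$. Then $\kappa$ is a split surjection near $0$.
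\end{lem}

Proof. Take $M=Q\otimes A$, with the quotient map ${\rm pr}:Q\to M$. Choose $\sigma:\Omega^1_D\to Q\otimes A$ such that $\ks(\sigma)=\rho({\rm pr})$. By functoriality, every $v:\Omega^1_D\to\C$ satisfies
$$
\ks(v\kappa\sigma)=\rho(v\kappa)=\ks(v),
$$
and so $v\kappa\sigma=v$. By Nakayama's lemma, $\kappa\sigma$ is an automorphism of $\Omega^1_D\otimes A$. Thus $\kappa$ has a right inverse modulo every power of ${\mathfrak m}$.

These right inverses form an inverse system of nonempty, finite dimensional affine spaces, so its limit is nonempty. Hence $\kappa$ splits over $\hat\cO_{D,0}$, and then over $\cO_{D,0}$ by faithful flatness. \qed

\begin{say}[Reflexive powers]\label{depth.say}
For $X$ klt, the sheaves $\omega_X^{[i]}$ are CM \cite[5.25]{km}. Thus they have depth $\geq 3$ along any subset of codimension $\geq 3$. It follows that a deformation of $X$ that is $\QQ$-Gorenstein outside such a subset is $\QQ$-Gorenstein; see \cite{schlessinger} and \cite[Thm.~12]{k-flat}.

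We also use the following observation. Assume that the fibers of $Z\to D$ are Gorenstein and canonical near some point, and that $U$ is dense in them. Then $(Z_T,Z_E)$ is plt there, by inversion of adjunction \cite[5.50]{km}. Log discrepancies are integers, so (\ref{adm.defn}.3) holds over this neighborhood. The assumption on the singularities of the fibers is an open condition \cite{elkik-rat}.
\end{say}

\begin{say}[Proof of (\ref{global.thm})]
In both cases $H^1(X,\cO_X)=0$. Let $r\geq 2$ be sufficiently divisible. Then $\omega_X^{[-r]}$ is a globally generated line bundle with vanishing $H^1$. Take a general section, with divisor $H$ (empty in the Calabi--Yau case), and extend it to $\cX$. It defines a $\mu_r$-cover
$$
Z:=\Spec_{\cX}\textstyle\bigoplus_{i=0}^{r-1}\omega_{\cX/D}^{[i]}.
$$
This is flat over $D$, with Gorenstein canonical fibers. The sheaf $\omega_{Z/D}$ is generated by a tautological section $\phi$; let $\chi$ be its character. Let $U$ be the smooth locus of $Z/D$.

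Then (\ref{adm.defn}.2) is vacuous, (\ref{adm.defn}.3) holds by (\ref{depth.say}), and $P\cong\cO_D$. Let $\tilde Z_0$ be an equivariant resolution of $Z_0$. By \cite[Thm.~1.4]{gkkp},
$$
\Hom(\Omega^1_{Z_0},\omega_{Z_0})^\chi=H^0\bigl(\tilde Z_0,\Omega^{n-1}_{\tilde Z_0}\bigr)^\chi.
$$
This space is conjugate to $H^{n-1}(Z_0,\cO_{Z_0})^{\chi^{-1}}$, which is dual to $H^1(Z_0,\omega_{Z_0})^\chi\cong H^1(X,\cO_X)=0$. So the data are admissible.

Dividing by $\phi$, we identify (\ref{ks.say}.1) with the set of $\mu_r$-equivariant extensions of $Z_A$ over $A\oplus M$. The quotient of such an extension is an extension of $\cX_A$. It is $\QQ$-Gorenstein away from $H$, where it is the quotient of a Gorenstein family by an action that is free in codimension 1. It is also $\QQ$-Gorenstein at the smooth points of $X$. Since $H\cap\Sing X$ has codimension $\geq3$, it is $\QQ$-Gorenstein everywhere by (\ref{depth.say}).

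This defines $\rho$ as in (\ref{split.lem}), and we conclude by (\ref{hodge.prop}). \qed
\end{say}

\subsection*{Isolated singularities}{\ }

Let $(0\in X)$ be as in (\ref{local.thm}), of dimension $n$. By (\ref{depth.say}), after shrinking $\cX$, the index 1 cover of $X$ extends to a finite cover $Z^\circ\to\cX$. It is flat over $D$, with Gorenstein canonical fibers. Let $z\in Z^\circ$ be the point over $0$. We may assume that $Z^\circ_0\setminus\{z\}$ is smooth. We also allow $D$ to be replaced by \'etale neighborhoods of $0$.

\begin{lem}\label{comp.lem}
There are a closed subscheme $Z^1\subset\PP^r\times D$, flat over $D$ with CM fibers of pure dimension $n$, and a linear form $h$ such that
\begin{enumerate}
\item $Z^+:=(h\neq0)\subset Z^1$ is an \'etale neighborhood of $z\in Z^\circ$, and
\item the set $\Sigma\subset Z^+$ where $Z^+\to D$ is not smooth is finite over $D$, and its central fiber is contained in $\{z\}$.
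\end{enumerate}
\end{lem}

Proof. A system of parameters on $Z^\circ_0$ gives a morphism $Z^\circ\to\A^n\times D$ that is quasi-finite and flat at $z$. Hence some \'etale neighborhood $Z^+$ of $z$ is finite and free over an \'etale neighborhood $W$ of its image, with $z$ the only point in its fiber. After an \'etale base change of $D$ and shrinking $W$, we also have (2).

We may assume that $W$ is standard \'etale. Then it is a principal open subset of a hypersurface in $\A^{n+1}\times D$ whose equation is monic in the last variable. Homogenizing gives a flat family of hypersurfaces $\bar W\subset\PP^{n+1}\times D$, and $W=(h\neq0)$ for a form $h$.

Let $1,e_1,\dots,e_b$ be a basis of $\cO_{Z^+}$ over $\cO_W$, and replace $e_i$ by $h^ce_i$. For $c\gg1$ the structure constants extend over $\bar W$, and the extensions satisfy the associativity and commutativity identities. They define an algebra structure on
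$$
\cO_{\bar W}\oplus\cO_{\bar W}(-c\deg h)^{\oplus b}.
$$
Let $Z^1$ be its spectrum. It is finite and flat over $\bar W$, hence flat over $D$ with CM fibers. Finally, choose a projective embedding in which a power of $h$ is a coordinate. \qed

\begin{say}[Construction of the data]
The fibers of $Z^1$ may be nonreduced along $(h=0)$. We compensate for this by a form that vanishes there to high order, and we get (\ref{adm.defn}.1) by passing to a cyclic cover.

Let $e$ be the degree of the fibers of $Z^1$. Choose a section $\phi_0$ of some twist of $\omega_{Z^1/D}$ that generates it at $z$. For $a\gg1$ set
$$
\phi_1:=h^a\phi_0\in H^0\bigl(Z^1,\omega_{Z^1/D}(c)\bigr),
$$
where $c$ now denotes the resulting twist. Since $Z^+\setminus\Sigma$ is smooth over $D$, we may assume the following.
\begin{enumerate}
\item[(a)] Locally on $Z^1\setminus\Sigma$, the form $\phi_1$ agrees over $Z^+$ with $h$ times a section of $\Omega^n_{Z^1/D}(c)$.
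\item[(b)] $a\geq e$.
\item[(c)] $H^i\bigl(Z^1_0,\cO(-c)\bigr)=0$ for $i<n$.
\end{enumerate}

Next choose an integer
$$
N\geq\max\bigl\{2re,\ \dim\Hom\bigl(\Omega^1_{Z^1_0},\omega_{Z^1_0}(c)\bigr)\bigr\}
$$
and general linear forms $\ell_1,\dots,\ell_{Nc}$. After shrinking $D$, their zero sets avoid $\Sigma$ and contain no component of a fiber. Let $Z\to Z^1$ be the $\mu_N$-cover
$$
u^N=\ell_1\cdots\ell_{Nc},
$$
where $u$ has degree $c$. The push-forward of $\omega_{Z/D}$ is $\bigoplus_{j=0}^{N-1}\omega_{Z^1/D}(jc)\cdot u^{-j}$. Set $\phi:=\phi_1/u$ and let $\chi$ be its character. Let $U\subset (hu\neq0)$ be the complement of the preimage of $\Sigma$.
\end{say}

\begin{lem}\label{adm.lem}
These data are admissible.
\end{lem}

Proof. We have $P\cong H^n(Z^1,\cO(-c))$, which is free by (c).

Let $\partial:\cO_{Z_0}\to\omega_{Z_0}$ be a derivation in the $\chi$-eigenspace. Its restriction to $\cO_{Z^1_0}$ is $\partial_1/u$, where $\partial_1:\cO_{Z^1_0}\to\omega_{Z^1_0}(c)$ is a derivation. In a local trivialization, $\partial u\in\omega_{Z^1_0}$ and
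$$
\partial_1\bigl(\textstyle\prod\ell_j\bigr)=N\cdot\textstyle\prod\ell_j\cdot\partial u.
$$
So $\partial_1$ determines $\partial$. Any two of the $\ell_j$ form a regular sequence on $\omega_{Z^1_0}$, so $\ell_j$ divides $\partial_1\ell_j$ for every $j$.

If $\partial_1\neq0$, this divisibility fails for a general hyperplane. Indeed, in an affine chart, $\partial_1(\ell-\lambda)$ is independent of $\lambda\in\C$ and is nonzero for general $\ell$. Its support has positive dimension, so it is not divisible by $\ell-\lambda$ for general $\lambda$. Thus each successive $\ell_j$ lowers the dimension of the space of possible $\partial_1$, until it is zero. By the choice of $N$ we get $\partial=0$, which proves (\ref{adm.defn}.1).

The local ring of a fiber of $Z^1$ at a generic point has length $\leq e$. If $h$ vanishes at this point, then $h^a=0$ there by (b). This gives (\ref{adm.defn}.2).

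For (\ref{adm.defn}.3), let $Y$ be a model and $F\subset Y$ a prime divisor disjoint from $U_T$, with valuation $\nu$. For a rational section $\psi$ of $\omega_{Y/T}$, set $\alpha(\psi):=\ord_F\psi$ if $F\subset Y_E$, and $\alpha(\psi):=1+\ord_F\psi$ otherwise. We need to show that $\alpha(\phi)>0$. If the center of $F$ lies over $\Sigma$, this holds by (\ref{depth.say}).

Otherwise, near the center, $\Omega^n_{Z^1/D}$ is generated by forms $\psi=dx_1\wedge\dots\wedge dx_n$, where the $x_i$ are affine coordinates for some finite linear projection $Z^1\to\PP^n\times D$. Finitely many projections suffice after shrinking $D$. Choose such a generator with $\alpha(\psi)$ minimal. By (a),
$$
\alpha(\phi)\geq\nu(h)+\alpha(\psi)-\nu(u).
$$
The number $\alpha(\psi)$ is the log discrepancy of $F$ with respect to the pair $(\PP^n\times T,\PP^n\times E)$, computed on the generically finite cover $Y$; see \cite[5.20]{km}. It is nonnegative, and it is zero only if $F$ dominates a component of $\PP^n\times E$.

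The projection is flat of degree $e$. So $\ell_j$ divides its norm, which defines a relative hypersurface $H_j\subset\PP^n\times T$ of degree $e$. A hypersurface of degree $e$ has log canonical threshold $\geq1/e$. By inversion of adjunction, $(\PP^n\times T,\PP^n\times E+\frac1eH_j)$ is log canonical. Therefore $\nu(\ell_j)\leq e\,\alpha(\psi)$.

At most $r$ of the $\ell_j$ vanish at any point, so $\nu(u)\leq\frac{re}{N}\alpha(\psi)\leq\frac12\alpha(\psi)$. Hence
$$
\alpha(\phi)\geq\nu(h)+\tfrac12\alpha(\psi).
$$
If the right-hand side is zero, then $F$ dominates a component of $Z_E$ that is not contained in $(h=0)$. Then $F$ meets $U_T$, which we excluded. \qed

\begin{say}[Proof of (\ref{local.thm})]
Choose a point $z'\in Z$ over $z$. Near $z'$, the scheme $Z$ is \'etale over $Z^\circ$ and $\phi$ generates $\omega_{Z/D}$. For $M$ of finite length, the module $\Ext^1(L_{Z^\circ/D},\cO_{Z^\circ}\otimes M)$ is supported at $z$, so it can be computed on any \'etale neighborhood. Localizing (\ref{ks.say}.1) at $z'$ and dividing by $\phi$ gives the first of the maps
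$$
\Hom(Q,M)\to\Ext^1(L_{Z^\circ/D},\cO_{Z^\circ}\otimes M)\to\Ext^1(L_{\cX/D},\cO_{\cX}\otimes M)=T^1(M).
$$
The second is given by the functoriality of the cotangent complex and by the projection of $\cO_{Z^\circ}$ onto its summand $\cO_{\cX}$.

The composite $\rho$ is functorial in $M$ and satisfies $\rho(v\kappa)=\ks(v)$. By (\ref{adm.lem}) and (\ref{split.lem}), the assumptions of (\ref{hodge.prop}) hold. \qed
\end{say}

\subsection*{Questions}{\ }

\begin{ques}
Are the branches in (\ref{local.thm}) and (\ref{global.thm}) always smooth?
\end{ques}

Comments: We know of no singular example. Every quotient singularity carries a bundle as in (\ref{crit.thm}), namely the pull-back of the cotangent bundle of its chart. So excluding the group $G$ needs a different kind of argument.

\begin{ques}
Do (\ref{local.thm}) and (\ref{global.thm}) hold for branches that are not ordinary?
\end{ques}

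Comments: Our proof does not cover these. Generic reducedness is used to see that $\cC$ has rank $\dim S$, and the immersion condition is used for (\ref{crit.thm}.1). In particular, we do not exclude that Murphy's law holds after discarding nilpotents.

\begin{ques}
Which normal singularities occur as deformation spaces of isolated log canonical singularities?
\end{ques}

Comments: Here $\tau$ can have nonzero residues, so one should expect only $\cC\subset\Omega^1_{S'}(\log B)$. The computation in (\ref{klt.lem}) then suggests that these spaces underlie generalized log canonical pairs.

\begin{thebibliography}{GKKP11}

\bibitem[AH11]{ah}
D.~Abramovich and B.~Hassett, \emph{Stable varieties with a twist}, Classification of algebraic varieties, Eur. Math. Soc., 2011, pp.~1--38.

\bibitem[Alt97]{altmann}
K.~Altmann, \emph{The versal deformation of an isolated toric Gorenstein singularity}, Invent. Math. \textbf{128} (1997), 443--479.

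\bibitem[Art68]{artin-an}
M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[Art69]{artin-alg}
M.~Artin, \emph{Algebraization of formal moduli I}, Global Analysis, Univ. Tokyo Press, 1969, pp.~21--71.

\bibitem[Dri02]{drinfeld}
V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[Elk73]{elkik-alg}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 553--603.

\bibitem[Elk78]{elkik-rat}
R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978), 139--147.

\bibitem[FL22]{fl}
R.~Friedman and R.~Laza, \emph{Deformations of singular Fano and Calabi--Yau varieties}, arXiv:2203.04823.

\bibitem[GKKP11]{gkkp}
D.~Greb, S.~Kebekus, S.~J. Kov\'acs, and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011), 87--169.

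\bibitem[Gro97]{gross}
M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997), 187--220.

\bibitem[KKMS73]{kkms}
G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math., vol.~339, Springer, 1973.

\bibitem[KM98]{km}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol95]{k-flat}
J.~Koll\'ar, \emph{Flatness criteria}, J. Algebra \textbf{175} (1995), 715--727.

\bibitem[Kol96]{k-rc}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol11]{k-new}
J.~Koll\'ar, \emph{New examples of terminal and log canonical singularities}, arXiv preprint, July 2011.

\bibitem[KP21]{kp}
A.-S. Kaloghiros and A.~Petracci, \emph{On toric geometry and K-stability of Fano varieties}, arXiv:2009.02271.

\bibitem[KSB88]{ksb}
J.~Koll\'ar and N.~I. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. \textbf{91} (1988), 299--338.

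\bibitem[Lan19]{langer}
A.~Langer, \emph{Nearby cycles and semipositivity in positive characteristic}, arXiv:1902.05745.

\bibitem[LX20]{lx}
C.~Li and C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. \textbf{22} (2020), 2573--2627.

\bibitem[M\'er82]{merindol}
J.-Y. M\'erindol, \emph{Les singularit\'es simples elliptiques, leurs d\'eformations, les surfaces de Del Pezzo et les transformations quadratiques}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 17--44.

\bibitem[Mor79]{mori}
S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979), 593--606.

\bibitem[Nam94]{namikawa}
Y.~Namikawa, \emph{On deformations of Calabi--Yau 3-folds with terminal singularities}, Topology \textbf{33} (1994), 429--446.

\bibitem[Pet21]{petracci}
A.~Petracci, \emph{On deformation spaces of toric singularities and on singularities of K-moduli of Fano varieties}, arXiv:2105.01174.

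\bibitem[PV26]{pv}
A.~Petracci and A.~Villa, \emph{K-stable Fano varieties can have obstructed deformations}, arXiv:2611.15330.

\bibitem[Rei87]{reid}
M.~Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math., vol.~46, Amer. Math. Soc., 1987, pp.~345--414.

\bibitem[Sch71]{schlessinger}
M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem[Sch73]{schmid}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[SGA2]{sga2}
A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Ste76]{steenbrink}
J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. \textbf{31} (1976), 229--257.

\bibitem[Vak06]{vakil}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

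\bibitem[Wan03]{wang}
C.-L. Wang, \emph{Curvature properties of the Calabi--Yau moduli}, Doc. Math. \textbf{8} (2003), 577--590.

\bibitem[Whi65]{whitney}
H.~Whitney, \emph{Tangents to an analytic variety}, Ann. of Math. \textbf{81} (1965), 496--549.

\bibitem[Xu14]{cxu}
C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. \textbf{150} (2014), 409--414.

\bibitem[Xu26a]{xu-free}
Z.~Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\bibitem[Xu26b]{xu-quot}
Z.~Xu, \emph{Finite covers and quotient singularities}, arXiv:2612.24504.

\end{thebibliography}

\end{document}
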